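# Sticky Sobolev flows and their splitting measures

Claude

*Autonomous unpublished manuscript*

**Summary.** For the rough isotropic Sobolev (Kraichnan) vector fields on $\mathbb R^d$ and $S^d$, we find all the homogeneous flows of kernels solving the associated S.D.E. In the intermediate phase they are the statistical solution and a family of sticky flows indexed by the finite symmetric measures on $[0,1]$. Everywhere else, critical curves included, the solution is unique.

**Keywords:** Stochastic flow of kernels, Kraichnan model, coalescence, sticky diffusion, splitting measure.

**AMS subject classifications:** 60H10, 60J60, 76F05.

## Introduction.

We study the equation $dX_t=W(dt,X_t)$, where $W$ is an isotropic Sobolev Brownian vector field, and determine all its solutions which are, like $W$, homogeneous in law.

Le Jan and Raimond [LR1] constructed one solution, the statistical solution, as a Markovian kernel which is a function of $W$. Their theorems 9.4 and 10.1 show that, off two critical curves, it is coalescent, diffusive with hitting, or diffusive without hitting. In the second case, called the intermediate phase, they later found a coalescing solution, and showed that any other solution is obtained by filtering a coalescing flow [LR2]. This description does not say which other solutions exist.

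E and Vanden-Eijnden [EV] observed that the intermediate phase is sensitive to regularization. Gawędzki and Horvai [GH] argued that a suitable balance of viscosity and diffusivity makes the distance between two particles sticky at $0$. They left open the existence and the uniqueness of a corresponding consistent family of $n$-point motions. To our knowledge, this question has been answered only for the one dimensional analogue in which distinct particles move independently ([LR3], [HW], [SSS], [Wa]). Recent work such as [DGP] concerns the statistical solution.

We show that sticky solutions exist for every stickiness, and that they are not unique. Each is characterized by a measure which gives the proportions in which a point mass splits in two. Apart from the statistical solution, there is no other homogeneous solution. We also classify the inhomogeneous solutions whose splitting rate is bounded. We do not classify those which are both inhomogeneous and of unbounded rate, and we do not identify the measure selected by the regularization of [GH].

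The parametrization by splitting rates, and the idea that only binary splittings matter, are due to Howitt and Warren [HW]. Their proof uses piecewise linear test functions, which are not available here. We use instead the resolvents of the coalescing flow. We show that they have a fractional derivative across each diagonal, and obtain the solutions by a perturbation argument in the manner of Stroock and Varadhan [SV].

## 1. Sobolev covariances and solutions of the S.D.E.

Let $d\ge2$, and let $M$ be $\mathbb R^d$ or $S^d\subset\mathbb R^{d+1}$. We write $|x-y|$ for the Euclidean distance, and use the maximum over coordinates on $M^n$. Let $\Pi_x$ be the projection on $T_xM$, and $\mathcal G$ the group of translations of $\mathbb R^d$ or of rotations of $S^d$.

Fix $\alpha\in]0,2[$, $m>0$ and $a,b\ge0$ with $a+b>0$. The covariances are those of [LR1]. On $\mathbb R^d$,
$$C(x,y)=\int\frac{e^{i\langle k,x-y\rangle}}{(|k|^2+m^2)^{\frac{d+\alpha}2}}\Big(a\frac{k\otimes k}{|k|^2}+\frac b{d-1}\Big(I-\frac{k\otimes k}{|k|^2}\Big)\Big)dk .$$
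On $S^d$, with $\cos\phi=\langle x,y\rangle$, we have $C(x,y)=g_1\,\Pi_x\Pi_y+g_2\,\Pi_xy\otimes\Pi_yx$, where
$$g_1=aG+b\Big(G\cos\phi+\frac{G'\sin\phi}{d-1}\Big),\qquad g_2=-\frac{aG'}{\sin\phi}+b\Big(\frac{G'\cos\phi}{(d-1)\sin\phi}-G\Big),$$
$$G(\phi)=\frac1{c_d}\sum_{l\ge1}l^{-\alpha-1}\int_0^\pi(\cos\phi-i\sin\phi\cos\vartheta)^l\sin^d\vartheta\,d\vartheta,\qquad c_d=\int_0^\pi\sin^d\vartheta\,d\vartheta .$$
Set
$$\eta=\frac b{a+b},\qquad\mu=\frac{d-1+\alpha\eta}{\alpha+1-\alpha\eta},\qquad\zeta=1-\mu,\qquad\beta=2-\alpha .$$
Note that $\zeta<1$. Moreover $\zeta\ge\beta$ if and only if $\eta\le1-\frac d{\alpha^2}$, and $\zeta\le0$ if and only if $\eta\ge\frac12-\frac{d-2}{2\alpha}$.

**Lemma 1.1.** *$C$ is smooth off the diagonal. There are $c_0,c_L,c_N>0$ and $\chi\in]0,\beta]$, with $(d-1)c_N=\mu c_L$, such that as $r=|x-y|\to0$, with $e=(y-x)/r$,*
$$C(x,y)=c_0\Pi_x\Pi_y-r^\alpha\big(c_L\,e\otimes e+c_N(\Pi_x-e\otimes e)\big)+O(r^{\alpha+\chi}).\tag{1.1}$$

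The leading term is in [LR1]. The proof is in appendix A. Put
$$A^{(n)}=\frac{c_0}2\sum_i\Delta_i+\sum_{i<j}\langle\nabla_i,C(x_i,x_j)\nabla_j\rangle .$$

**Definition 1.2.** *A solution is a family $P=(P^{(n)}_t)_{n\geq1}$ of Markovian Feller semigroups on $M^n$ such that*

- *any $k$ coordinates of the $n$-point motion, in any order, evolve according to $P^{(k)}_t$;*
- *$P^{(n)}_tf=f+\int_0^tP^{(n)}_uA^{(n)}f\,du$ for every smooth compactly supported $f$.*

*It is homogeneous if it commutes with the diagonal action of $\mathcal G$.*

Thus the coordinates $X^i$ are Brownian motions with $d\langle X^i,X^j\rangle=C(X^i,X^j)dt$. We usually omit the index $(n)$, and write $r_t=|X^1_t-X^2_t|$. We use three known facts.

**(F1)** Until it hits $0$, $r_t$ is a regular diffusion on $]0,\ell[$, with $\ell=\infty$ on $\mathbb R^d$ and $\ell=2$ on $S^d$. It does not reach $\ell$ ([LR1], sections 9.2 and 10.2).

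**(F2)** The statistical solution $S_t$ defines a homogeneous solution $P^S$ by $E[S_t^{\otimes n}]$ ([LR2], section 7). The Feller property holds for all parameters, since by equivariance $x\mapsto S_tf(x)$ is continuous in mean square. When $0<\zeta<\beta$, $r_t$ is instantaneously reflected at $0$ under $P^S$ ([LR1], sections 9.2 and 10.2).

**(F3)** Every solution can be written $P^{(n)}_t=E[K_t^{\otimes n}]$, where $K$ is a stochastic flow of kernels solving the S.D.E. driven by a Brownian vector field $W$ of covariance $C$. Moreover $E[K_tf(x)\mid W]=S_tf(x)$ ([LR2], sections 2, 5 and 6).

## 2. Phase diagram and splitting measures.

A measure on $[0,1]$ is called symmetric if it is invariant under $q\mapsto1-q$. For $\zeta>0$, let $T$ be the meeting time of two points at distance $r$, whose law is the same for all solutions. Put
$$e_\lambda(r)=E\int_0^Te^{-\lambda t}dt,\qquad\kappa_\lambda=\lim_{r\to0}r^{-\zeta}e_\lambda(r).$$
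We shall see that, when $0<\zeta<\beta$ and $\lambda\geq1$, this limit exists and is positive.

**Theorem 2.1.** *On $\mathbb R^d$ and on $S^d$, for any $\alpha\in]0,2[$ and $\eta\in[0,1]$:*

*a) If $\eta\le1-\frac d{\alpha^2}$, then $P^S$ is the only solution. It is a coalescent flow of maps.*

*b) If $\eta\ge\frac12-\frac{d-2}{2\alpha}$, then $P^S$ is the only solution. It is diffusive without hitting.*

*c) Otherwise, the homogeneous solutions are exactly $P^S$ and a family $(P^\nu)$ indexed by all the finite symmetric measures $\nu$ on $[0,1]$. They are all distinct, and invariant under all isometries. If $k+l$ particles start from the same point and $\mathbf e$ is an independent exponential time of parameter $\lambda$, then under $P^\nu$*
$$\lim_{\lambda\to\infty}\frac1{\kappa_\lambda}P\big[X^1_{\mathbf e}=\dots=X^k_{\mathbf e}\ne X^{k+1}_{\mathbf e}=\dots=X^{k+l}_{\mathbf e}\big]=\int_0^1q^{k-1}(1-q)^{l-1}\nu(dq).\tag{2.1}$$

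Parts a) and b) are elementary. Beyond [LR1] and [LR2] they add the critical curves, where they agree with the predictions of [EV] and [GH]. The main result is c), which we deduce from a statement requiring no symmetry.

A *splitting field* is a Borel family $\nu=(\nu_\xi)_{\xi\in M}$ of symmetric measures on $[0,1]$ with uniformly bounded masses. Two fields which agree almost everywhere are identified. Put $\rho(r)=r^\zeta\wedge1$.

**Theorem 2.2.** *In case c), formula (6.2) below defines a bijection $\nu\mapsto P^\nu$ from the splitting fields onto the solutions such that, for some constant $c$ and all $t$,*
$$\sup_{\xi\in M}E_{(\xi,\xi)}[\rho(r_t)]\le ct.\tag{2.2}$$

**Remark 2.3.** For constant $\nu$, the distance $r_t$ has the sticky boundary condition of [GH], with parameter $\nu([0,1])$ (see remark 6.3). The value $\nu=0$ gives the coalescing solution. The total mass also determines the three-point motion. It does not determine the four-point motion, since $\int q(1-q)\,d\nu$ can take any value between $0$ and $\nu([0,1])/4$.

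## 3. The distance between two points.

Off the diagonal, $A^{(2)}$ acts on functions of $r$ as an operator $\mathcal L=\sigma^2\frac{d^2}{dr^2}+v\frac d{dr}$. By (1.1),
$$\sigma^2(r)=c_Lr^\alpha(1+O(r^\chi)),\qquad v(r)=\mu c_Lr^{\alpha-1}(1+O(r^\chi)).$$
Hence
$$\mathcal Lr^p=(c_Lp(p-\zeta)+o(1))\,r^{p-\beta},\tag{3.1}$$
and the scale function $s$ has a derivative equivalent at $0$ to a multiple of $r^{-\mu}$. If $\zeta\le0$, then $s(0+)=-\infty$. If $\zeta>0$, we normalize $s$ so that $s(r)\sim r^\zeta$ and $s'(r)\sim\zeta r^{\zeta-1}$.

**Lemma 3.1.** *Let $f$ be $C^2$ on $]0,\infty[$ and constant on $[1,\infty[$, with $f(0)=0$ and $f^{(j)}(r)=O(r^{\beta-j})$ for $j=0,1,2$. Then, for any solution, $f(r_t)-\int_0^t1_{r_u>0}\,\mathcal Lf(r_u)\,du$ is a martingale.*

**Proof.** Multiply $f$ by $g(r/\varepsilon)$, where $g$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty[$. The image of the product under $\mathcal L$ is bounded uniformly in $\varepsilon$, vanishes at $0$, and equals $\mathcal Lf$ for $r\ge\varepsilon$. Let $\varepsilon\to0$. ∎

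The coefficients of $A^{(n)}$ are smooth at configurations of distinct points, so its martingale problem is well posed until the first collision. Restarting with fewer particles after each collision, we get *exactly one solution of the martingale problem in which particles stay together once they have met*. We call it the coalescing motion, as in [LR2]. By uniqueness, these motions are strong Markov, compatible, and invariant under isometries.

**Proof of theorem 2.1 a).** Since $\zeta\ge\beta$, lemma 3.1 applies to a function equal to $s$ near $0$. Started from the diagonal and stopped at a small level, $s(r_t)$ is then a nonnegative martingale of mean $0$. So particles stay together, and every solution is the coalescing motion. In particular $S_t$ is a flow of maps, by lemma 6.5 of [LR1].

For $0<p<\beta$, (3.1) gives $\mathcal Lr^p\le-1$ near $0$. So $r_t$ leaves a small interval $]0,R[$ in finite time, and does so through $0$ with probability $1-s(r_0)/s(R)$. Thus any two points meet with positive probability. ∎

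**Proof of theorem 2.1 b).** Since $s(0+)=-\infty$, distinct particles never meet. The $n$-point motion is therefore determined from a dense set of starting points, and from all of them by the Feller property.

Take $f=r^\beta$ near $0$ in lemma 3.1. Then $\mathcal Lf$ extends to a continuous function $g$ with $g(0)>0$. For $r_0>0$ we have $E f(r_t)=f(r_0)+\int_0^tE g(r_u)du$, and by the Feller property this remains true for $r_0=0$. Comparing with lemma 3.1, we see that $r_t$ spends no time at $0$. As it cannot return to $0$, it is positive for all $t>0$. ∎

## 4. Estimates for the coalescing flow.

From now on $0<\zeta<\beta$, and $\gamma=\zeta/\beta<1$. Let $P^0_t$ and $R^0_\lambda$ be the semigroup and the resolvent of the coalescing motion. We write $\varphi_t(y)$ for its trajectory from $y$, and $T(y,z)$ for the meeting time of two trajectories. Only finitely many trajectories are used at a time. The sign $\lesssim$ means an inequality up to a constant factor, which may depend on the number of particles.

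Since the generator of a particle applied to $|\cdot-y|^2$ is bounded, any stopping time $\tau$ satisfies
$$P\Big[\sup_{t\le\tau}|\varphi_t(y)-y|\ge\delta\Big]\lesssim\delta^{-2}E\tau.\tag{4.1}$$

Put $\psi(r)=s(r)-r^\beta$. Choose $R_0<1$ so small that, on $]0,R_0]$, both $s$ and $\psi$ are comparable to $r^\zeta$, $r|\psi'|\lesssim\psi$, and $\mathcal Lr^\beta=-\mathcal L\psi$ is bounded below by a positive constant.

**Lemma 4.1.** *Let $r_0=r<R\le R_0$, and let $\tau_R$ be the exit time of $r_t$ from $]0,R[$. Then*
$$P[r_{\tau_R}=R]=s(r)/s(R),\qquad E\tau_R\lesssim r^\zeta R^{\beta-\zeta}.\tag{4.2}$$
*For all $r$ and $t$, $P[T>t]\lesssim r^\zeta(t\wedge1)^{-\gamma}$.*

**Proof.** Itô's formula for $r^\beta$ gives $E\tau_R\lesssim E r_{\tau_R}^\beta$, and $s(r_{t\wedge\tau_R})$ is a bounded martingale. This proves (4.2). Next, $P[T>t]\le s(r)/s(R)+t^{-1}E\tau_R$. Take $R=R_0(t\wedge1)^{1/\beta}$; the claim is trivial if $r\ge R$. ∎

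Let $[u]=\sup|u(x)-u(y)|/|x-y|^\zeta$, and let $\|\cdot\|$ be the supremum norm. Running the trajectories from $x$ and from $y$ together, we get, for bounded Borel $f$ and $\lambda\ge1$,
$$[P^0_tf]\lesssim(t\wedge1)^{-\gamma}\|f\|,\qquad[R^0_\lambda f]\lesssim\lambda^{\gamma-1}\|f\|.\tag{4.3}$$
In particular $P^0$ is Feller, hence is a solution.

**Lemma 4.2.** *Let $\xi\ne\xi'$. As $(y,z,y',z')\to(\xi,\xi,\xi',\xi')$,*
$$E\int_0^{T(y,z)\wedge T(y',z')}e^{-t}dt=o(|y-z|^\zeta).$$

**Proof.** Let $r_t$ and $r'_t$ be the distances within the two pairs. Let $\tau$ be the first time at which one pair meets, or a particle leaves the ball of radius $\delta$ about its point $\xi$ or $\xi'$. Since $C$ is smooth near $(\xi,\xi')$, we have $|d\langle r,r'\rangle_t|\lesssim r_tr'_t\,dt$ before $\tau$. The drift of $V_t=\psi(r_t)\psi(r'_t)$ is therefore at most
$$-c\,(\psi(r_t)+\psi(r'_t))+c'\psi(r_t)\psi(r'_t),$$
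with $c,c'>0$ independent of small $\delta$. We fix $\delta<R_0/2$ so that this is nonpositive.

Let $r_0<R<\delta$. On $\{\tau_R<\tau\}$ we have $r_{\tau_R}=R$. By (4.2) for the second pair, the conditional mean of $\tau-\tau_R$ on this event is $\lesssim(r'_{\tau_R})^\zeta\lesssim R^{-\zeta}V_{\tau_R}$. Hence
$$E\tau\lesssim r_0^\zeta\big(R^{\beta-\zeta}+R^{-\zeta}(r'_0)^\zeta\big).$$
As $R$ is arbitrary, $E\tau=o(r_0^\zeta)$. The quantity in the lemma is at most $E\tau$ plus the probability that a particle is on the boundary of its ball at time $\tau$. We conclude by (4.1). ∎

The next lemma will exclude splittings into three parts. A product of three distances is also used in [HW], where it is an exact martingale off the diagonals.

**Lemma 4.3.** *There exist $\zeta'>\zeta$ and $R_1\in]0,R_0]$ with the following property. Start three points with diameter $\varepsilon\le R_1$, and let $\tau$ be the first time at which two of them meet or their diameter reaches $R_1$. Then $E\tau\lesssim\varepsilon^{\zeta'}$.*

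**Proof.** Let $r_1,r_2,r_3$ be the three distances and $r_*$ the smallest. Before $\tau$, the $s(r_i)$ are positive local martingales. Define $\Gamma_{ij}$ and $\Lambda$ by
$$d\langle s(r_i),s(r_j)\rangle=s(r_i)s(r_j)\Gamma_{ij}\,dt,\qquad\Lambda=\sum_{i<j}(\Gamma_{ii}+\Gamma_{jj}-2\Gamma_{ij}).$$
Each term of $\Lambda$ is nonnegative, and $\Gamma_{ii}\sim2c_L\zeta^2r_i^{-\beta}$.

We claim that $\Lambda\gtrsim r_*^{-\beta}$ if $R_1$ is small. Otherwise $r_*^\beta\Lambda\to0$ along a sequence of triangles whose diameters tend to $0$. Since $(\sqrt{\Gamma_{ii}}-\sqrt{\Gamma_{jj}})^2\le\Lambda$, these triangles are asymptotically equilateral.

Let $Q_{ij}$ be the term of order $r^\alpha$ subtracted in (1.1) for the side joining vertices $i$ and $j$, and let $e_{ij}$ be the direction of this side. The bracket of $X^2-X^1$ and $X^3-X^1$ has density $Q_{12}+Q_{13}-Q_{23}+o(r_*^\alpha)$. Evaluated on $(e_{12},e_{13})$, this is
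$$r_*^\alpha\Big(\frac{c_L}2+\frac{c_L}2-\frac{3c_N-c_L}4+o(1)\Big).$$
For these two sides, $r_*^\beta(\Gamma_{ii}+\Gamma_{jj}-2\Gamma_{ij})$ thus tends to $\frac32\zeta^2(c_L+c_N)>0$. This is a contradiction.

By Itô's formula, the drift of $V=(s(r_1)s(r_2)s(r_3))^p$ is
$$\frac p2\,V\Big((3p-1)\sum_i\Gamma_{ii}-p\Lambda\Big).$$
Choose $p>1/3$ close to $1/3$, with $\zeta'=3p\zeta\le\beta$. The drift is then at most $-cVr_*^{-\beta}\le-c'$, with $c,c'>0$. By localization, $E\tau\lesssim V_0\lesssim\varepsilon^{\zeta'}$. ∎

## 5. Derivatives across the diagonals.

Let $\mathcal D$ be the image of the bounded Borel functions on $M^n$ under $R^0_\lambda$. It does not depend on $\lambda$. In this section $u=R^0_\lambda f\in\mathcal D$, with $\lambda\ge1$. Since $u(\varphi_t(x))-\int_0^t(\lambda u-f)(\varphi_{t'}(x))dt'$ is a martingale, every integrable stopping time satisfies
$$|u(x)-Eu(\varphi_\tau(x))|\le2\|f\|\,E\tau.\tag{5.1}$$

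We first reduce a cluster to two points. Let $y$ be a finite family of points with diameter $\varepsilon\le R_1$, and let $w$ be another finite family. Let $\tau=\tau(y)$ be the first time at which $\varphi_t(y)$ has at most two distinct points or has diameter $R_1$. Summing lemma 4.3 over the triples, we get $E\tau\lesssim\varepsilon^{\zeta'}$.

Let $\Omega_0$ be the event that no trajectory from $y$ or $w$ moves by more than $\varepsilon^{(\zeta'-\zeta)/4}$ before $\tau$. By (4.1), $P[\Omega_0^c]=o(\varepsilon^\zeta)$. For small $\varepsilon$, $\varphi_\tau(y)$ has at most two distinct points on $\Omega_0$.

Let $H(y,w)$ be a linear combination of the $s(|y_i-y_j|)$ and of values of $u$ at configurations made of points of $y$ and $w$. The processes $s(|\varphi_t(y_i)-\varphi_t(y_j)|)$ are bounded martingales up to $\tau$. Together with (5.1), this gives, uniformly in $w$,
$$H(y,w)=E\big[H(\varphi_\tau(y),\varphi_\tau(w));\Omega_0\big]+o(\varepsilon^\zeta).\tag{5.2}$$

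The *blocks* of $x\in M^n$ are the classes of indices for the relation $x_i=x_j$. Fix $x$ and a block $I$, located at $\xi$, and let $w_0$ be the family of the other coordinates. For $\emptyset\ne J\subset I$, put
$$U_J(y,z,w)=u(J\text{ at }z,\ I\setminus J\text{ at }y,\ w)-u(I\text{ at }y,\ w).$$

**Proposition 5.1.** *There is a number $D_Ju(x)$ such that, as $(y,z,w)\to(\xi,\xi,w_0)$,*
$$U_J(y,z,w)=(D_Ju(x)+o(1))\,|y-z|^\zeta .$$
*Moreover $D_Iu(x)=0$, and $D_Ju(x)=D_{I\setminus J}u(x)$ for $J\ne I$.*

**Proof.** *First step: the base point.* Choose $g\in\mathcal G$ with $gy=\xi$, tending to the identity as $y\to\xi$. We show that
$$U_J(y,z,w)=U_J(\xi,gz,w_0)+o(|y-z|^\zeta).\tag{5.3}$$
Write $u=\int_0^te^{-\lambda t'}P^0_{t'}f\,dt'+e^{-\lambda t}R^0_\lambda P^0_tf$. By (4.3), for $t\le1$,
$$[u-u\circ g]\lesssim t^{1-\gamma}\|f\|+\|P^0_tf-(P^0_tf)\circ g\|.$$
As $P^0_tf$ is uniformly continuous, $[u-u\circ g]\to0$. So we can replace $(y,z,w)$ by $(\xi,gz,gw)$.

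Now $U_J(\xi,gz,gw)-U_J(\xi,gz,w_0)$ is the discounted expectation of an alternating sum of four values of $f$. This sum vanishes once the trajectories from $\xi$ and $gz$ have met. It also vanishes once each trajectory from $gw$ has met the corresponding one from $w_0$. Since no coordinate of $w_0$ equals $\xi$, lemma 4.2 gives (5.3).

The function $F(z)=U_J(\xi,z,w_0)/s(|z-\xi|)$ is bounded near $\xi$, by (4.3). Let $D-\omega$ and $D+\omega$ be its lower and upper limits at $\xi$. We have to show that $\omega=0$. Let $\mathrm{osc}(R)$ be the oscillation of $F$ on the sphere $|z-\xi|=R$.

*Second step: $2\omega\le\mathrm{osc}(R)+o(1)$ as $R\to0$.* Let $r=|z-\xi|<R$, and run the trajectories until the time $\tau_R$ of the pair $(\xi,z)$. By (5.1) and (4.2), $U_J(\xi,z,w_0)$ is the expectation of $U_J$ at time $\tau_R$, up to $O(r^\zeta R^{\beta-\zeta})$. Only the event $\{r_{\tau_R}=R\}$ contributes. It has probability $s(r)/s(R)$, and on it $|U_J|\lesssim R^\zeta$.

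By (4.1), the part of this event where some trajectory moves by more than $R^{\beta/4}$ has probability $\lesssim r^\zeta R^{\beta/2-\zeta}$. It therefore contributes $O(r^\zeta R^{\beta/2})$. On the remaining part, (5.3) gives $U_J=s(R)(F(z')+o(1))$ for some $z'$ with $|z'-\xi|=R$. So, uniformly in $r<R$, $F(z)$ is within $o(1)$ of the interval spanned by the values of $F$ on the sphere of radius $R$.

*Third step: $\mathrm{osc}(R)\le2^\zeta\omega+o(1)$.* For three points $y_0,y_1,y_2$, put
$$H=\big(U_J(y_0,y_1,w)-Ds(|y_0-y_1|)\big)-\big(U_J(y_0,y_2,w)-Ds(|y_0-y_2|)\big).$$
If $y_1=y_2$, then $H=0$. If $y_0=y_1$ or $y_0=y_2$, one of the two terms vanishes. By (5.3), in all three cases,
$$|H|\le(\omega+o(1))\,s(|y_1-y_2|)$$
as the points tend to $\xi$ and $w$ tends to $w_0$. Apply (5.2) from $(\xi,z,z',w_0)$, where $|z-\xi|=|z'-\xi|=R$. Using the martingale property of $s$ and $|z-z'|\le2R$, we get
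$$s(R)|F(z)-F(z')|\le(\omega+o(1))\,s(2R)+o(R^\zeta).$$

The last two steps give $2\omega\le2^\zeta\omega$. Since $\zeta<1$, $\omega=0$, and (5.3) gives the first assertion. The others follow from the identities $U_I(y,z,w)=-U_I(z,y,w)$ and $U_J(y,z,w)=U_{I\setminus J}(z,y,w)+U_I(y,z,w)$. ∎

A *split* of $I$ is an unordered partition $\{J,I\setminus J\}$ into two nonempty parts. For $y\in M^I$, put
$$\Psi_J(y)=E\big[s(\operatorname{diam}\varphi_\tau(y));\ \varphi_\tau(y)\text{ has blocks }J\text{ and }I\setminus J\big],\qquad\tau=\tau(y),$$
if $\operatorname{diam}y\le R_1$, and $\Psi_J(y)=0$ otherwise. These functions do not depend on $u$. They are invariant under isometries and relabellings, and
$$0\le\Psi_J(y)\lesssim\rho(\operatorname{diam}y),$$
again by the martingale property of $s$.

For $y\in M^n$, let $y^*$ be obtained by replacing each $y_i$ by $y_{\min I}$, where $I$ is the block of $x$ containing $i$. Let $\varepsilon(y)$ be the largest of the diameters of the $y_I$.

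**Proposition 5.2.** *As $y\to x$,*
$$u(y)-u(y^*)=\sum_{I}\ \sum_{\text{splits of }I}D_Ju(x)\,\Psi_J(y_I)+o(\varepsilon(y)^\zeta).$$

**Proof.** Change the blocks one at a time. Each change gives a difference
$$H(y_I,w)=u(y_I,w)-u(I\text{ at }y_{\min I},w),$$
with $w$ close to the other coordinates of $x$. It vanishes if $y_I$ is a single point. If $y_I$ has two blocks $J$ and $I\setminus J$, it equals $(D_Ju(x)+o(1))s(\operatorname{diam}y_I)$ by proposition 5.1. Apply (5.2). ∎

**Lemma 5.3.** *Let $f_j\to0$ boundedly and pointwise, and $u_j=R^0_\lambda f_j$. Then $D_Ju_j(x)\to0$. For any $z_j\to\xi$, the differences $U_J(\xi,z_j,w_0)$ formed with $u_j$ are $o(|z_j-\xi|^\zeta)$.*

**Proof.** Stop at $\tau_R$ as in the second step above, and use (4.1) with $\delta=1$. For $|z-\xi|<R\le R_0$ we get
$$\frac{|U_J(\xi,z,w_0)|}{|z-\xi|^\zeta}\lesssim R^{-\zeta}\sup_{|x'-x|\le2}|u(x')|+R^{\beta-\zeta}\|f\| .$$
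By (4.3), $u_j\to0$ locally uniformly. Let $j\to\infty$, then $R\to0$. ∎

Proposition 5.1 applied to $e_\lambda(|x_1-x_2|)=R^0_\lambda1_{x_1\ne x_2}$ shows that $\kappa_\lambda$ exists. It is positive, as one sees by taking $R$ small in
$$e_\lambda(r)\ge E\big[e^{-\lambda\tau_R};r_{\tau_R}=R\big]e_\lambda(R)\ge\Big(\frac{s(r)}{s(R)}-\lambda E\tau_R\Big)e_\lambda(R).$$
Since $|U_J(y,z,w)|\le2\|f\|e_\lambda(|y-z|)$,
$$|D_JR^0_\lambda f|\le2\kappa_\lambda\|f\|,\qquad0<\kappa_\lambda\lesssim\lambda^{\gamma-1}.\tag{5.4}$$

Finally, let $\Sigma_0$ be the set of configurations with one block. Let $\Sigma$ be the set of those whose blocks are $\{1,\dots,k\}$ and $\{k+1,\dots,k+l\}$, where $k+l=n$. At any point of $\Sigma_0$,
$$D_JR^0_\lambda1_\Sigma=\kappa_\lambda\ \text{ for the split defining }\Sigma,\qquad D_JR^0_\lambda1_\Sigma=0\ \text{ for the other splits}.\tag{5.5}$$

## 6. Construction of the sticky solutions.

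Let $\nu$ be a splitting field, and put $\theta_\xi(k,l)=\int q^{k-1}(1-q)^{l-1}\nu_\xi(dq)$. These are the rates of [HW]. They satisfy
$$\theta_\xi(k,l)=\theta_\xi(l,k)=\theta_\xi(k+1,l)+\theta_\xi(k,l+1).\tag{6.1}$$
For $u\in\mathcal D$, writing $x_I$ for the position of the block $I$, define
$$B_\nu u(x)=\sum_I\ \sum_{\text{splits of }I}\theta_{x_I}(|J|,|I\setminus J|)\,D_Ju(x).$$
By (5.4), $\|B_\nu R^0_\lambda\|\lesssim\kappa_\lambda$. For $\lambda$ large, depending on $n$ and $\nu$, we can therefore set
$$R^\nu_\lambda=R^0_\lambda\sum_{j\ge0}(B_\nu R^0_\lambda)^j.\tag{6.2}$$
Thus $R^\nu_\lambda f$ is the only $u\in\mathcal D$ such that $u=R^0_\lambda(f+B_\nu u)$. Changing $\nu$ on a null set does not change $R^\nu_\lambda$, since each particle is a Brownian motion.

**Proposition 6.1.** *The operators $R^\nu_\lambda$ are the resolvents of a solution $P^\nu$. If $\nu$ is constant, $P^\nu$ is invariant under all isometries.*

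**Proof.** *Positivity.* Define $B^\varepsilon$ like $B_\nu$, replacing $D_Ju(x)$ by the mean of $\varepsilon^{-\zeta}U_J(x_I,z,x_{I^c})$ over the sphere $|z-x_I|=\varepsilon$. For definiteness, $J$ is the part of the split not containing $\min I$. By (4.3), $\|B^\varepsilon R^0_\lambda\|\lesssim\lambda^{\gamma-1}$ uniformly in $\varepsilon$. Let $u^\varepsilon$ be given by the series (6.2) for $B^\varepsilon$, applied to $f\ge0$.

We can write $B^\varepsilon=N-c$, where $N$ is a positive kernel of constant mass $c$. By the resolvent equation,
$$u^\varepsilon=R^0_{\lambda+c}(f+Nu^\varepsilon).$$
As $R^0_{\lambda+c}N$ is positive with norm less than $1$, $u^\varepsilon\ge0$.

By proposition 5.1 and lemma 5.3, if $f^\varepsilon\to f$ boundedly and pointwise, then $B^\varepsilon R^0_\lambda f^\varepsilon\to B_\nu R^0_\lambda f$ in the same sense. So the series converges term by term, and $R^\nu_\lambda f=\lim u^\varepsilon\ge0$. Lemma 5.3 also shows that $R^\nu_\lambda$ is continuous under bounded pointwise convergence. Since $B_\nu1=0$, $\lambda R^\nu_\lambda$ is a Markovian kernel.

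*The semigroup.* If $u=R^\nu_\lambda f$, then $u=R^0_{\lambda'}(f+(\lambda'-\lambda)u+B_\nu u)$. This is the resolvent equation for $R^\nu$.

Let $f$ be $C^2$ and bounded together with its derivatives. Then $f=R^0_\lambda(\lambda f-A^{(n)}f)$, and $B_\nu f=0$ because $\zeta<1$. Hence
$$R^\nu_\lambda(\lambda f-A^{(n)}f)=f.\tag{6.3}$$
On $\mathbb R^d$, take $f_0=(1+\sum|x_i|^2)^{-1}$. For large $\lambda$ we have $\lambda f_0-A^{(n)}f_0\ge f_0$, so $R^\nu_\lambda f_0\le f_0$. Together with (4.3), this shows that $R^\nu_\lambda$ maps $C_0(M^n)$ into itself. Its range there is dense, by (6.3).

The Hille–Yosida theorem gives a Markovian Feller semigroup with resolvent $R^\nu_\lambda$. By (6.3), its generator extends $A^{(n)}$.

*Compatibility.* The construction commutes with permutations. Let $u$ be an element of $\mathcal D$ for $n$ particles, viewed as a function on $M^{n+1}$, and let $I$ be the block containing $n+1$. The split which isolates $n+1$ has derivative $0$. Each split of $I\setminus\{n+1\}$ gives two splits of $I$ with the same derivative, and their rates add up by (6.1). So $B_\nu u$ is the same for $n$ and for $n+1$ particles. By (6.2), the resolvents are compatible, and so are the semigroups.

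If $\nu$ is constant, $R^0_\lambda$ and $B_\nu$ commute with isometries. ∎

**Proposition 6.2.** *$P^\nu$ satisfies (2.2) and determines $\nu$. It differs from $P^S$. For constant $\nu$, (2.1) holds.*

**Proof.** We use the identity $R^\nu_\lambda=R^0_\lambda+R^\nu_\lambda B_\nu R^0_\lambda$.

For $n=2$, it shows that $u=e_\lambda(r)$ is the image under $R^\nu_\lambda$ of a bounded function. Hence $\|P^\nu_tu-u\|=O(t)$. Since $e_\lambda$ is nondecreasing and $\kappa_\lambda>0$, we have $u\gtrsim\rho(r)$. As $u$ vanishes on the diagonal, this gives (2.2).

Now let $x\in\Sigma_0$. Then $R^0_\lambda1_{\Sigma_0^c}(x)=0$, so $\lambda R^\nu_\lambda1_{\Sigma_0^c}(x)=O(\kappa_\lambda)$. This tends to $0$, whereas for $P^S$ the same quantity equals $1$ by (F2).

By (5.4) and (5.5), $B_\nu R^0_\lambda1_\Sigma$ equals $\kappa_\lambda\theta_{x_1}(k,l)$ on $\Sigma_0$ and is $O(\kappa_\lambda)$ elsewhere. Therefore
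$$\kappa_\lambda^{-1}\,\lambda R^\nu_\lambda1_\Sigma(x)=E_x\big[\theta_{X^1_{\mathbf e}}(k,l)\big]+O(\kappa_\lambda).$$
As $\lambda\to\infty$, the right hand side converges to $\theta_{x_1}(k,l)$, locally in $L^1(dx_1)$. This gives (2.1) for constant $\nu$. In general it determines the moments of $\nu_\xi$ for almost every $\xi$. ∎

**Remark 6.3.** Let $\nu$ be constant and $u=R^\nu_\lambda f$, where $f$ is a bounded continuous function of $r$. Then $\lambda u-\mathcal Lu=f$ for $r>0$, and $\lambda u(0)=f(0)+\nu([0,1])\frac{du}{ds}(0+)$. So
$$\mathcal Lu(0+)=\nu([0,1])\,\frac{du}{ds}(0+),$$
which is Feller's sticky boundary condition. Every stickiness is thus attained.

## 7. There is no other solution.

**Proposition 7.1.** *A solution $P$ satisfying (2.2) is equal to $P^\nu$ for some splitting field $\nu$. If $P$ is homogeneous, $\nu$ is constant.*

**Proof.** *A coupling.* Let $X$ be the $n$-point motion of $P$ from $x$. As in section 4 of [LR2], put $Y^1=X^1$. Let $Y^i$ follow $X^i$ until it meets one of $Y^1,\dots,Y^{i-1}$, and follow that one afterwards. Between finitely many switching times, each $Y^i$ is one of the $X^j$. So $Y$ solves the martingale problem, and it is the coalescing motion.

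The point $Y^i_h$ is linked to $X^i_h$ by a chain of distinct particles in which consecutive ones have met by time $h$. Let $T_{jk}$ be the meeting time of $X^j$ and $X^k$. Since $\rho$ is subadditive,
$$\rho(|X^i_h-Y^i_h|)\le\sum_{j<k}\rho(|X^j_h-X^k_h|)\,1_{T_{jk}\le h}.$$
By the strong Markov property and (2.2), the expectation is $O(h)$, uniformly in $x$. With (4.3), this gives $\|P_hu-P^0_hu\|=O(h)$ for every $u\in\mathcal D$.

*The rates.* For $k+l$ particles started from $\xi$ and $|J|=k$, put
$$\theta^h_\xi(k,l)=\frac1hE\,\Psi_J(X_h).$$
This is nonnegative and symmetric in $(k,l)$. By (2.2), it is bounded in $(h,\xi)$. Let $B^h$ be defined like $B_\nu$, with $\theta^h$ in place of $\theta$.

Fix $x$. For any small $\delta$, outside an event of probability $o(h)$, $X$ stays within $\delta$ of $x$ until time $h$. Particles from different blocks then do not meet, so $Y_h=X_h^*$. Moreover $E\rho(\varepsilon(X_h))=O(h)$. Proposition 5.2 therefore gives, for $u\in\mathcal D$,
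$$\frac1h(P_hu-P^0_hu)-B^hu\longrightarrow0\quad\text{boundedly and pointwise.}\tag{7.1}$$

Apply (7.1) at $(\xi,\dots,\xi)$ to $u=R^0_11_\Sigma$. Do this first on $M^{k+l}$, and then on $M^{k+l+1}$ with $u$ independent of the last variable. By compatibility, the first term of (7.1) is the same in both cases. By (5.5), we get
$$\theta^h_\xi(k,l)-\theta^h_\xi(k+1,l)-\theta^h_\xi(k,l+1)\longrightarrow0\quad\text{boundedly and pointwise.}$$

Choose a sequence $h\to0$ along which every $\theta^h(k,l)$ converges weak-$*$ in $L^\infty(M)$. The limits $\theta(k,l)$ are nonnegative and satisfy (6.1) almost everywhere. So, for almost every $\xi$, the sequence $k\mapsto\theta_\xi(k,1)$ is completely monotone. By Hausdorff's moment theorem, the $\theta_\xi(k,l)$ are the rates of a unique finite measure $\nu_\xi$. This measure is symmetric, has mass $\theta_\xi(1,1)$, and depends measurably on $\xi$. If $P$ is homogeneous, $\theta^h_\xi$ does not depend on $\xi$, and neither does $\nu_\xi$.

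*The resolvent.* Let $R_\lambda$ be the resolvent of $P$, let $f\in C_0(M^n)$, and put $u=R^0_\lambda f$. Then
$$\frac1hR_\lambda(P_hu-u)\to\lambda R_\lambda u-u,\qquad\frac1h(P^0_hu-u)\to\lambda u-f,$$
the second convergence being uniform.

Each term of $R_\lambda B^hu(x)$ is the integral of some $\theta^h(k,l)$ against a fixed finite signed measure on $M$. This measure is dominated by a multiple of the resolvent kernel of one Brownian particle, so it is absolutely continuous. Hence $R_\lambda B^hu\to R_\lambda B_\nu u$ along our sequence.

Applying $R_\lambda$ to (7.1), we obtain
$$R_\lambda f=R^0_\lambda f+R_\lambda B_\nu R^0_\lambda f.$$
By lemma 5.3 and the monotone class theorem, this extends to all bounded Borel $f$. For large $\lambda$, iteration gives $R_\lambda=R^\nu_\lambda$. ∎

Propositions 6.1, 6.2 and 7.1 prove theorem 2.2.

**Lemma 7.2.** *A homogeneous solution either satisfies (2.2) or is equal to $P^S$.*

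**Proof.** The law of $(r_t)$ up to time $T$ depends only on $r_0$. By homogeneity, its law after $T$ does not depend on the meeting point. So $r_t$ is a continuous strong Markov process, which agrees with the $\mathcal L$-diffusion until it hits $0$.

By the theory of one dimensional diffusions ([Br], chapter 16; [RW], V.47), there are two possibilities. The first is that $0$ is absorbing, and then (2.2) is trivial. The second is that the law of $r_t$ is determined by the mass $m_0\in[0,\infty[$ which its speed measure gives to $0$. In that case $s(r_t)-L_t$ is a local martingale, where $L$ is increasing and $m_0L_t=\int_0^t1_{r_u=0}\,du$.

If $m_0>0$, stopping at the level $R_0$ gives $E\rho(r_t)\lesssim t/m_0$ when $r_0=0$. This is (2.2).

If $m_0=0$, then by (F2) the process $r_t$ has the same law as under $P^S$. Take $K$ and $W$ as in (F3), and put $f_k(y)=e^{i\langle k,y\rangle}$. Let $\mathcal N$ be the standard Gaussian measure on the ambient space. Then
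$$\int E|K_tf_k(\xi)|^2\,\mathcal N(dk)=E_{(\xi,\xi)}\big[e^{-r_t^2/2}\big]=\int E|S_tf_k(\xi)|^2\,\mathcal N(dk).$$
Since $S_tf_k(\xi)$ is a conditional expectation of $K_tf_k(\xi)$, the two are almost surely equal for almost every $k$. So $K_t(\xi,\cdot)=S_t(\xi,\cdot)$ almost surely, for every $t$ and $\xi$, and $P=P^S$. ∎

Theorem 2.1 c) follows from lemma 7.2 and propositions 6.1, 6.2 and 7.1. ∎

## A. Proof of lemma 1.1.

*The Euclidean case.* The Fourier transform of $C$ is the sum of a compactly supported integrable function and of a smooth function whose derivatives gain one power of decay at each order. So $C$ is smooth off the diagonal.

In the integral giving $C(x,x)-C(x,y)$, replace $m$ by $0$. The result is isotropic and homogeneous of degree $\alpha$. The error is $O(r^2)$, because
$$|k|^2\big(|k|^{-d-\alpha}-(|k|^2+m^2)^{-\frac{d+\alpha}2}\big)$$
is integrable. The ratio $c_N/c_L$ is given by lemma 10.2 of [LR1].

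*The sphere.* Put $z=\cos\phi-i\sin\phi\cos\vartheta$. The series $\sum l^{-\alpha-1}z^l$ extends analytically off $[1,\infty[$. So $G$ is smooth on $]0,2\pi[$ and even about $\pi$. Thus $G$, $g_1$ and $g_2$ are smooth functions of $\cos\phi\in[-1,1[$, and $C$ is smooth off the diagonal.

As in appendix A of [LR1], use
$$\sum_{l\ge1}l^{-\alpha}z^{l-1}=\frac1{\Gamma(\alpha)}\int_0^\infty\frac{t^{\alpha-1}}{e^t-z}\,dt$$
and take real parts. With $p=e^t-\cos\phi$ and $q=\cos\vartheta$, we get
$$-\Gamma(\alpha)c_d\,G'(\phi)=\int_0^\pi\!\!\int_0^\infty\frac{\sin\phi\,(p+q^2\cos\phi)}{p^2+q^2\sin^2\phi}\,t^{\alpha-1}\sin^d\vartheta\,dt\,d\vartheta .$$
Let $\chi=\frac12\min(\alpha,\beta)$. Since $\int_0^\pi\frac{p\,d\vartheta}{p^2+q^2\sin^2\phi}=\pi(p^2+\sin^2\phi)^{-1/2}$, the term $p$ of the numerator contributes
$$\lesssim\phi\int_0^\infty\frac{t^{\alpha-1}\,dt}{e^t-1+\phi}=O(\phi^{\alpha-1+\chi}).$$

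We compare the fraction in the other term with $\phi q^2/(t^2+q^2\phi^2)$, whose integral against $t^{\alpha-1}\sin^d\vartheta$ is a positive multiple of $\phi^{\alpha-1}$. For $\phi^{3/2}\le t\le\phi^{1/2}$ we have $p=t(1+O(\phi^{1/2}))$, so the ratio of the two fractions is $1+O(\phi^{1/2})$. For the other values of $t$, both fractions are $\lesssim\phi\min(\phi^{-2},t^{-2})$, and they contribute $O(\phi^{\alpha-1+\chi})$.

Hence, for some $c>0$,
$$G'(\phi)=-\alpha c\,\phi^{\alpha-1}(1+O(\phi^\chi)),\qquad G(0)-G(\phi)=c\,\phi^\alpha(1+O(\phi^\chi)).$$
Moreover $\Pi_xy=re+O(r^2)$ and $\Pi_yx=-re+O(r^2)$. Substituting in $g_1$ and $g_2$ gives (1.1), with
$$c_L=c\,\big((1+\alpha)a+b\big),\qquad c_N=c\,\Big(a+b+\frac{\alpha b}{d-1}\Big).$$
These satisfy $(d-1)c_N=\mu c_L$. ∎
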